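\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage{hyperref}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\title[]{Finite time blow-up for SQG patches in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In every smooth bounded planar domain, a regular patch of the inviscid SQG equation can reach the boundary in finite time, with self-similar blow-up of its curvature.
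\end{abstract}
\maketitle

\section{Introduction}
The surface quasigeostrophic equation (SQG) was put forward in \cite{CMT} as a model for the formation of fronts and of singularities. It has global weak solutions for $L^2$ data, both without boundaries \cite{Res} and in smooth bounded domains \cite{CN}. These existence theorems do not say whether a regular solution can break down, or whether temperature that starts away from the boundary can arrive there. We show that both happen for patches, the weak solutions that are characteristic functions of moving regions.

SQG patches are locally well posed \cite{Rod,Gan,CCG,GNP}, down to $H^2$ boundaries \cite{CS}. Computations suggest that they form singularities \cite{CFMR,SD}, but two arcs cannot collide while remaining regular \cite{GS,KL,JZ1}. Singularities have been constructed for the modified laws $u=\nabla^\perp(-\Delta)^{-1+a/2}\theta$. This was done for patches that touch the boundary of a half-plane from the start, when $0<a<1/3$ \cite{KRYZ,GP}; for initially touching patches in the plane, when $0<a\le 1/3$ \cite{JZ2}; and for unbounded fronts, when $7/4<a<2$ \cite{GSP}. Smooth data in the half-plane were treated in \cite{Zl} for $0<a\le1/2$. None of these works covers SQG, which is the case $a=1$.

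Let $\Omega\subset\Rr^2$ be a bounded domain with smooth boundary, or a half-plane, and let $\Lambda$ be the square root of its Dirichlet Laplacian. We consider
\begin{equation}\label{SQG}
\pa_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp\psi,\qquad \psi=\Lambda^{-1}\theta .
\end{equation}
A \emph{$C^m$ patch solution} on $[0,T)$ is a distributional solution $\theta=1_{D(t)}$ such that $\overline{D(t)}\subset\Omega$ is compact and $\pa D(t)$ is a simple closed curve with a regular parametrization in $C^1([0,T);C^m)$. We denote the curvature of $\pa D(t)$ by $\varkappa(t)$.

\begin{theo}\label{main}
Let $\zeta_*\in\pa\Omega$, let $m\ge3$ be an integer and let $1<b\le\frac{51}{50}$. There exist $T>0$ and a $C^m$ patch solution on $[0,T)$ such that, as $\tau=(T-t)/\pi\to0$,
\begin{equation}\label{rates}
\dist(D(t),\pa\Omega)\asymp\tau^b,\qquad \|\varkappa(t)\|_{L^\infty}\asymp\tau^{b-2},\qquad \|\varkappa(t)\|_{L^2}\asymp\tau^{b-\frac32}.
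\end{equation}
The curves $\pa D(t)$ converge in $C^1$ to a curve that passes twice through $\zeta_*$. In coordinates $(x,y)$ that flatten $\pa\Omega$ near $\zeta_*$, the patch is locally $\{(X(t)+x,y):h_1(t,x)<y<h_2(t,x)\}$, where $X=O(\tau)$ and
\begin{equation}\label{asym}
\big|\pa_x^j\big(h_i(t,x)-\tau^bW_i(x/\tau)\big)\big|\le C(\tau+|x|)^{b+\frac{b-1}2-j},\qquad 0\le j\le m,
\end{equation}
with smooth profiles $0<W_1<W_2$.
\end{theo}

\begin{rema}
Odd reflection of the half-plane solution gives a singularity in $\Rr^2$: two bounded $C^m$ patches of opposite sign, initially at positive distance, collide in finite time and their $H^2$ norms blow up. Four arcs meet at the singular point, so the criteria of \cite{GS,KL} do not apply. The regularity $m$ is arbitrary but finite, and the solution depends on $m$. We make no claim of stability.
\end{rema}

Near the singular point the patch is a thin filament along the wall. Its long waves obey a $2\times2$ system that is \emph{elliptic} in space-time, and this system has self-similar solutions whose thickness $\tau^b$ shrinks faster than their length $\tau$. Ellipticity means that perturbations grow at the rate $\tau^{-b}$ in both directions of time, so we do not correct the profile by solving a Cauchy problem. We solve the linearized equation by duality and leave the initial datum free. This is possible because waves that are too short to be unstable travel along the filament and never stop.

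The linear instability of pairs of SQG fronts is studied in \cite{HSZ}, and long-wave descriptions of pinch-off are surveyed in \cite{EF}. Ellipticity was used to construct singular vortex sheets in \cite{DR,CO}. Our linear estimate is a positive commutator argument in the manner of Kato \cite{Kato} and H\"ormander \cite{Hor}, and we use paraproducts in place of a Nash--Moser iteration as in \cite{Hor2}.

\section{Preliminaries}
Let $x$ be the arclength on $\pa\Omega$ measured from $\zeta_*$, $c_\Omega(x)$ the curvature of $\pa\Omega$, $y_0$ the signed distance to $\pa\Omega$, and $y=y_0-c_\Omega y_0^2/2$. The resulting chart $\kappa(x,y)$ preserves area, and the Euclidean metric reads $dx^2+dy^2+O(y)$. We orient $x$ so that $\kappa$ preserves orientation. After dilating space and time we may assume that $\kappa$ is defined for $|x|,|y|\le20$, with $\Omega$ corresponding to $y>0$.

We write $z=(x,y)$ and $\bar z=(x,-y)$, and we let $G(z,z')$ be $\pi$ times the kernel of $\Lambda^{-1}$ in these coordinates. The factor $\pi$ is absorbed in the unit of time, and the singular time is moved to $0$, so that $\tau=-t\in(0,1]$. The kernel $G$ is symmetric and vanishes at $y=0$. For the half-plane it equals
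\[
G_0(z,z')=\tfrac12|z-z'|^{-1}-\tfrac12R^{-1},\qquad R=|z-\bar z'| .
\]
The next lemma is proved in Appendix B.

\begin{lemm}\label{green}
For $z,z'\in(-10,10)\times(0,10)$ we have $|\pa_z^\gamma G|\le C_\gamma|z-z'|^{-1-|\gamma|}$ and
\[
G=\tfrac12|\kappa(z)-\kappa(z')|^{-1}-\tfrac12R^{-1}+G_1 .
\]
The function $G_1$ is bounded, and remains so after the application of any product of the vector fields $\pa_x+\pa_{x'}$, $R\pa_x$, $R\pa_y$, $y'\pa_{y'}$.
\end{lemm}

The edges $z_i(x)=(x,h_i(x))$ of a strip $h_1<y<h_2$ move according to $\pa_th_i=\pa_x[\psi(z_i)]$. For a flat strip in the half-plane, $\psi(z_i)$ equals
\[
F_i(h)=\int_{h_1}^{h_2}\log\frac{h_i+y}{|h_i-y|}\,dy .
\]
The long-wave system is $\pa_th=\pa_xF(h)=M(h)\pa_xh$. Differentiating $F$ gives
\[
M=\begin{pmatrix}p-B&A\\-A&p+B\end{pmatrix},\qquad p=\log\frac{h_2}{h_1},\quad A=\log\coth\frac p2,\quad B=\log\frac2{\sinh p}.
\]
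With $S=\sinh^2(p/2)$ we have $A-B=\log(1+S)$ and $A+B=\log(1/S)$. Hence $\Delta=A^2-B^2$ is positive for $0<p\le1$, and the eigenvalues $p\pm i\sqrt\Delta$ of $M$ are not real.

\begin{lemm}\label{profile}
For $1<b\le\frac{51}{50}$ the long-wave system has a solution $H=\tau^bW(x/\tau)$ that is smooth on $\{\tau\ge0\}\setminus\{(0,0)\}$ and satisfies $0<H_1<H_2\le eH_1$ there.
\end{lemm}
\begin{proof}
The profile equation is $(\xi-M)W'=bW$. It is equivalent to
\begin{equation}\label{ode}
p'=-\frac{b\,\Pi(p)}{(\xi-p)^2+\Delta},\qquad (\log W_2)'=b\,\frac{\xi-p+B-Ae^{-p}}{(\xi-p)^2+\Delta},
\end{equation}
where $\Pi=2A\cosh p-2B=4AS+2\log(1+S)$. For $0<p\le1$ we have $A\le\log\frac2p+\frac{p^2}{12}$, $4S\le p^2(1+\frac{p^2}{11})$, $2\log(1+S)\le\frac{p^2}2$ and $S<0.272$. Therefore
\begin{equation}\label{Pi}
0<\frac{\Pi}{p^2}\le\log\frac2p+\frac23,\qquad \frac\Pi\Delta=\frac{2S}{\log(1+S)}+\frac{2S+2}{\log(1/S)}\le\frac{17}4 .
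\end{equation}
We solve \eqref{ode} with $p(0)=p_0>0$ small. For $\xi>0$ the function $p$ decreases and $|p'|\le Cp/(\xi-p)^2$, so $p$ stays positive and has a positive limit.

For $\xi<0$ we claim that $p<1$. Otherwise $\eta=p-\xi$ is a smooth function of $p\in[p_0,1]$, with $\eta(p_0)>0$ and $d\eta/dp=1+(\eta^2+\Delta)/(b\Pi)$. Completing a square gives
\[
\frac d{dp}\big(\eta\log^2p\big)\ge\Big(1+\frac\Delta{b\Pi}\Big)\log^2p-\frac{b\Pi}{p^2}.
\]
The integral of the left side over $[p_0,1]$ is negative. By \eqref{Pi}, the integral of the right side has, as $p_0\to0$, a limit that is at least
\[
2\Big(1+\frac4{17b}\Big)-b\Big(\log2+\frac53\Big)>2.46-2.41>0 .
\]
This contradiction proves the claim. Finally, the equations for $p$ and $\log(W_2/|\xi|^b)$ in the variable $1/\xi$ are regular at $1/\xi=0$. This gives the smoothness up to $\tau=0$.
\end{proof}

Set $J_1=1$ and $J_2=-1$, and let $\chi$ be a function of $x'$. Substituting $y'=h_i(x)+y''$, we see that the derivative of $\int_{h_1<y'<h_2}\chi\, G(z_i(x),z')\,dz'$ with respect to $h$ in the direction $f$ is
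\begin{equation}\label{lin}
\sum_{j=1}^2J_j\int\chi\, G(z_i(x),z_j(x'))\big(f_i(x)-f_j(x')\big)dx'+f_i(x)\int_{h_1<y'<h_2}\chi\,(\pa_y+\pa_{y'})G(z_i(x),z')\,dz' .
\end{equation}
Let $\Sigma=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$, $\Xi=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, $d=h_2-h_1$ and $d^*=h_1+h_2$. Recall that $\int e^{iks}(s^2+a^2)^{-1/2}ds=2K_0(|k|a)$, where $K_\nu$ are the modified Bessel functions. For constant $h$, $G=G_0$ and $\chi=1$, the operator \eqref{lin} is thus the Fourier multiplier $Q^0(h,k)\Sigma$, where
\[
Q^0_{ii}=\log\frac{|k|dd^*}{4h_i}+\gamma_E+K_0(2|k|h_i),\qquad Q^0_{12}=Q^0_{21}=K_0(|k|d^*)-K_0(|k|d),
\]
and $\gamma_E$ is Euler's constant. In particular $Q^0(h,0)\Sigma=M(h)$.

\begin{lemm}\label{pos}
There are $c_0,C_0>0$ and $\vartheta\in C_0^\infty([0,\infty))$, equal to $1$ on $[0,1]$, such that for all values $h$ of $H$ and all $k$,
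\[
\pa_k(kQ^0)-C_0\,\vartheta(|k|d)\,(Q^0\Xi+\Xi Q^0)\ge c_0\log(e+k^2d^2).
\]
\end{lemm}
\begin{proof}
Let $k>0$. The matrices depend only on $kd$ and $p$, and $p$ ranges over a compact subset of $(0,1]$. Hence $2h_1\ge d$, $d^*\ge2d$ and $2h_2\ge3d$. The functions $K_0$ and $\tilde K(s)=sK_1(s)=-sK_0'(s)$ decrease, and to three decimals
\[
K_0(1),\,K_0(\tfrac32),\,K_0(2),\,K_0(3)=.421,\,.214,\,.114,\,.035,\qquad \tilde K(1),\,\tilde K(\tfrac32),\,\tilde K(3)=.602,\,.416,\,.120 .
\]
Put $\mu_\pm=\frac12(Q^0_{11}+Q^0_{22})\pm Q^0_{12}$. The eigenvalues of $-(Q^0\Xi+\Xi Q^0)$ are $2\mu_-$ and $-2\mu_+$. Both $\mu_\pm$ increase with $k$, because the matrix
\[
k\pa_kQ^0_{ij}=\tilde K(k|h_i-h_j|)-\tilde K(k(h_i+h_j))=\int_\Rr\frac{\sin(kh_is)\sin(kh_js)}{(1+s^2)^{3/2}}\,ds
\]
is nonnegative. At $k=0$ we have $\mu_-=A-B>0$. At $kd=1$ we have
\[
\mu_+\le\gamma_E-\log2+\log\cosh\tfrac12+\tfrac12\big(K_0(1)+K_0(3)\big)+K_0(2)-K_0(1)<-0.07 .
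\]
Thus $-(Q^0\Xi+\Xi Q^0)$ is uniformly positive for $kd\le1+\epsilon$, for some $\epsilon>0$.

Next let $kd\ge1$ and $Y=\tilde K-K_0$. Considering $[1,\frac32]$, $[\frac32,3]$ and $[3,\infty)$ separately, we find $0\le Y<0.39$ on $[1,\infty)$ and $Y<0.121$ on $[3,\infty)$. We have
\[
\pa_k(kQ^0_{ii})=1+\gamma_E+\log\frac{kd}2+\log\frac{d^*}{2h_i}-Y(2kh_i),\qquad \pa_k(kQ^0_{12})=Y(kd)-Y(kd^*).
\]
Since $d^*/(2h_2)\ge(1+e^{-1})/2$, the diagonal entries exceed $0.49+\log kd$ and $0.38+\log kd$. Also $0.49\cdot0.38>0.39^2$, so $\pa_k(kQ^0)\ge c+\log kd$ with $c>0$. It remains to take $\vartheta\ge0$ supported in $[0,1+\epsilon]$ and $C_0$ large.
\end{proof}

We now close the filament into a curve. Take smooth functions $\gamma_1,\gamma_2$ on $[-4,4]$ that vanish for $|x|\le2$ and satisfy $0<\gamma_1<\gamma_2<1$ elsewhere. Join their graphs by two simple caps in $\{4\le|x|<6,\ 0<y<2\}$. This gives a smooth closed curve, which we parametrize by a circle $\Gamma\ni\alpha$, with $d\alpha=dx$ on the first arc and $d\alpha=-dx$ on the second. We call the two arcs the \emph{neck}. We extend the curve to a smooth map $Z(\alpha,h)$, defined for small $|h|$, such that
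\[
Z_\alpha\wedge Z_h=1,\qquad Z=(x,\gamma_1+h)\ \text{on the first arc},\qquad Z=(x,\gamma_2-h)\ \text{on the second}.
\]
To do so, choose transversal segments and reparametrize each of them. In the neck we identify a function $h$ on $\Gamma$ with the pair of functions of $x$ given by $h_1=h$ on the first arc and $h_2=-h$ on the second. Formulas written for the neck hold on the caps with $\alpha$ in place of $x$ and $\Sigma=1$.

Let $r=(x^2+\tau^2)^{1/2}$ in the neck, extended to the caps as a function that is smooth and positive for $0\le\tau\le1$. Set
\[
\beta=b-1,\qquad\sigma=\beta/2,\qquad w=r^b,\qquad\lambda=\log(e+w^2k^2).
\]
Fix a small $c>0$ and an even $\chi\in C_0^\infty(-2c,2c)$ equal to $1$ on $[-c,c]$. Since $M$ is homogeneous of degree zero, we may multiply $W$ by a small constant, so that $|H|\ll cr$. We cut $H$ off in $3<|x|<4$ and regard it as a function on $\Gamma$. Fix $\eta_0\ll c$ so small that, whenever
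\begin{equation}\label{close}
|h-H|+r|\pa_\alpha(h-H)|\le\eta_0w,
\end{equation}
the curve $Z(\alpha,h(\alpha))$ is simple, lies in $y>0$, and satisfies $h_1\asymp h_2-h_1\asymp w$ for $|x|\le2$. We denote its interior by $D[h]$.

We write $f\in\cO^\mu$ if all the functions $r^{-\mu}(r\pa_\alpha)^jf$ are continuous and bounded for $t<0$. The space $\cH^{s,\mu}$ has the norm
\[
\|f\|_{s,\mu}^2=\sum_{j\le s}\iint r^{-2\mu}|(r\pa_\alpha)^jf|^2\,d\alpha\,dt
\]
for integers $s\ge0$. For other $s$ it is defined by interpolation and by the duality $(\cH^{s,\mu})'=\cH^{-s,-\mu}$. The symbol class $S^{l,\mu}$ is defined by
\[
|(r\pa_\alpha)^i(r^{-1}\pa_k)^ja(t,\alpha,k)|\le C_{ij}\,r^\mu\br{rk}^{l-j+i/8}.
\]
In the neck, symbols are $2\times2$ matrices whose off-diagonal entries vanish near $|x|=4$. We denote by $\Op a$ the Weyl quantization at fixed $t$, with kernel cut off to $|\alpha-\alpha'|\lesssim cr$.

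On an interval of length comparable to $r$, rescaled to unit length, these classes become the standard classes $S^l_{1,1/8}$. The following facts therefore hold uniformly in $t$ \cite[Sections 18.5, 18.6]{Hor}. Let $a\in S^{l,\mu}$ and $a'\in S^{l',\mu'}$.
\begin{itemize}
\item $\Op a$ maps $\cH^{s,\nu}$ to $\cH^{s-l,\nu+\mu}$, and $\cO^\nu$ to $\cO^{\nu+\mu}$.
\item $\Op a\Op a'$ has the symbol $aa'+\frac1{2i}(\pa_ka\,\pa_xa'-\pa_xa\,\pa_ka')$ modulo $S^{l+l'-7/4,\mu+\mu'}$.
\item If $a=a^*\ge0$, then $\br{(\Op a)v,v}\ge-C\|v\|^2_{l/2-7/16,-\mu/2}$ (the sharp G\aa rding inequality).
\end{itemize}

Let $P_0f=\pa_x(M(H)f)$ and $L_0=\pa_t-P_0$. In the next lemma $H$ is not cut off, and the spaces are taken over the whole half-plane $t<0$.

\begin{lemm}\label{hyd}
For each $\mu$, the operator $L_0$ has a linear right inverse $\mathcal R_\mu$ that is bounded from $\cH^{s,\mu}$ to $\cH^{s,\mu+1}$ for all integers $s\ge0$. If $g$ has bounded support and satisfies the bounds that define $\cO^\nu$, and if $\mu<\nu+1$, then $\mathcal R_\mu g\in\cO^\mu$.
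\end{lemm}
\begin{proof}
Extend $M(H)$ to a slightly larger sector as a smooth function, homogeneous of degree zero, without real eigenvalues. In the coordinates $\rho=\log r$ and polar angle $\phi$, the operator $r^{\mu+2}L_0^*r^{-\mu-1}$ is an elliptic first order system whose coefficients depend only on $\phi$. The Fourier transform in $\rho$ turns it into ordinary differential operators $\mathcal L_\xi$. For $v$ compactly supported in the angular interval, ellipticity gives $|\xi|\|v\|\le C\|\mathcal L_\xi v\|+C\|v\|$ in $L^2$. Hence $\|v\|\le C\|\mathcal L_\xi v\|$ for large $|\xi|$. For bounded $\xi$ the same bound follows from Gr\"onwall's inequality.

Thus $\|r^\mu v\|_{L^2}\le C\|r^{\mu+1}L_0^*v\|_{L^2}$ for test functions in the sector, and duality gives $\mathcal R_\mu$ for $s=0$. We apply it to data extended by zero to $t>0$; this extension preserves regularity in $x$. Interior elliptic estimates on dyadic annuli, applied to successive $x$-derivatives, give the bound for all $s$. The last assertion follows by Sobolev embedding on these annuli, since $g\in\cH^{s,\mu}$ and the equation controls $\pa_t\mathcal R_\mu g$.
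\end{proof}

We call an operator $P$ \emph{admissible} if it preserves real functions and has a Weyl symbol $ikQ\Sigma+e_0+e_1$, with $Q=Q^*\in S^{1/8,0}$, $e_0\in S^{1/8,-1}$ and $e_1\in S^{-1/2,-1}$, such that
\begin{enumerate}
\item[(i)] $|Q|+|k\pa_kQ|\le C\lambda$ and $r|\pa_xQ|+r|e_0|\le C_*+Cr^\sigma\lambda$;
\item[(ii)] $|(k\pa_k)^j(Q-Q^0(H,k))|\le Cr^\sigma\lambda$ for $|x|\le1$ and $j=0,1$;
\item[(iii)] $\br{wk}^jQ_{12}\in S^{1/8,0}$ for all $j$;
\item[(iv)] over $|x|\le1$, the symbol of $P-P_0$ belongs to $S^{2,\sigma-1}$.
\end{enumerate}
The main linear result is the following theorem, whose proof occupies Appendix A.

\begin{theo}\label{solv}
Let $n\ge2$ and $N\ge N_0$ be integers, where $N_0$ depends only on $n$, $H$ and $C_*$. Given bounds for the other constants and seminorms above, there are $T_0,C>0$ with the following property. If $P$ is admissible on $(-T_0,0)$ with these bounds and $g\in\cH^{n+1,N}$, then $\pa_tf-Pf=g$ has a solution on $(-T_0,0)\times\Gamma$ with
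\[
\|f\|_{n,N+1}+\|\pa_tf\|_{n-2,N}\le C\|g\|_{n+1,N}.
\]
The same holds for every smaller $T_0$.
\end{theo}

\section{Proof of Theorem \ref{main}}
We look for a patch $D[h(t)]+(X(t),0)$, with boundary $z=Z(\alpha,h)+(X,0)$. For a test function $\phi$,
\[
\frac d{dt}\int_D\phi=\int_D\pa_t\phi-\int_\Gamma\phi\,z_\alpha\wedge z_t\,d\alpha,\qquad \int_D\nabla^\perp\psi\cdot\nabla\phi=-\int_\Gamma\phi\,\pa_\alpha[\psi(z)]\,d\alpha .
\]
Hence $1_D$ solves \eqref{SQG} if $z_\alpha\wedge z_t=\pa_\alpha[\psi(z)]$, that is, if $\pa_th=\pa_\alpha[\psi(z)+\dot Xy]$.

We first freeze the distant part of the patch. Let $g$ satisfy \eqref{close}, let $|X|\le1$, both continuous in $t$, and translate both arguments of $G$ by $(X(t),0)$. With $(x_\alpha,y_\alpha)=Z(\alpha,0)$, put
\[
\chi_\alpha(z')=\chi\Big(\frac{x'-x_\alpha}r\Big)\chi\Big(\frac{y'-y_\alpha}r\Big),\qquad r=r(t,\alpha).
\]
Write $\chi_0$ for this function at the point $x=0$ of the neck. For $z=(x,y)=Z(\alpha,h(\alpha))$ define
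\begin{equation}\label{Psi}
\begin{gathered}
\Psi(h)=\int_{D[h]}\chi_\alpha G(z,z')\,dz'+\Phi,\qquad \Phi=\int_{D[g]}(1-\chi_\alpha)G(z,z')\,dz'+Vy,\\
V(t)=-\int_{D[g]}(1-\chi_0)\,\pa_yG(0,z')\,dz' .
\end{gathered}
\end{equation}
In the neck, $\Psi_i$ denotes the value of $\Psi$ on the $i$-th arc. By Lemma \ref{green},
\[
|V|\le C+C\int_0^2s^{b-2}ds=:V_* .
\]
It suffices to solve
\begin{equation}\label{goal}
\cE(h):=\pa_th-\pa_\alpha\Psi(h)=0,\qquad g=h,\qquad \dot X=V .
\end{equation}
All estimates below are uniform in $g$ and $X$.

We isolate the singular part of $\Psi$. The divergence theorem gives
\[
\int_D\frac{d\zeta'}{|\zeta'-\zeta|}=\int_{\pa D}\frac{(\zeta'-\zeta)\wedge d\zeta'}{|\zeta'-\zeta|}.
\]
Applying this with $\zeta=\kappa(z)$ and using Lemma \ref{green}, we obtain
\begin{equation}\label{struct}
\Psi(h)(\alpha)=\int\chi(s/r)\sgn(s)\,\mathcal N(\alpha,s,U_sh)\,ds+\Phi^*(\alpha,h(\alpha);h),
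\end{equation}
where
\[
U_sh=\Big(h(\alpha),\ \frac{h(\alpha+s)-h(\alpha)}s,\ \pa_\alpha h(\alpha+s)\Big)
\]
and $\mathcal N$ is real and smooth, with uniformly bounded derivatives. In the term $\Phi^*(\alpha,a;h)$, every kernel is evaluated at distance $\gtrsim w$ from its singularity. Therefore $\Phi^*$ is smooth in $(\alpha,a)$ for $|a-H|\le\eta_0w$, it is twice differentiable in $h\in C^1$, and each of its derivatives is bounded by a power of $1/r$. It depends on $h$ only within distance $Ccr$ of $\alpha$ and of the corresponding point of the other arc.

For real, compactly supported and sufficiently smooth $a(s)$, integration by parts gives
\begin{align*}
\int a(s)\sgn(s)\,i\eta e^{i\eta s}ds&=-2a(0)-\frac{2ia'(0)}\eta+O(\eta^{-2}),\\
\int a(s)\frac{e^{i\eta s}-1}{|s|}\,ds&=-2a(0)\log|\eta|+a_*+\frac{2ia'(0)}\eta+O(\eta^{-2}),
\end{align*}
with $a_*$ real. These expansions may be differentiated in $\eta$. Consequently, at unit scale, an operator $f\mapsto\int\sgn(s)\,a(\alpha,s)\cdot U_sf\,ds$ has the left symbol
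\begin{equation}\label{expand}
c_1(\alpha)\log\br\eta+c_2(\alpha)+ic_3(\alpha)\eta\br\eta^{-2}+O(\br\eta^{-2}),\qquad c_1,c_2,c_3\ \text{real}.
\end{equation}

\begin{lemm}\label{key}
Let $h$ satisfy \eqref{close} and $h-H\in\cO^{b+\sigma}$. Over $|x|\le1$ we have $\Psi(h)-F(h)\in\cO^{b+\beta}$, and the symbol of $\Psi'(h)-M(H)$ belongs to $S^{1,\sigma}$. Moreover $\pa_\alpha\Psi'(h)$ is admissible, with $C_*$ depending only on $H$.
\end{lemm}
\begin{proof}
Away from $x=0$, \eqref{struct} and \eqref{expand} show that the diagonal part of $\Psi'(h)$ has the real symbol $c_1\log\br k+c_2$ modulo order $-1$, and that the off-diagonal part is smoothing. This gives admissibility there. Now let $|x|\le1$ and $s=x'-x$.

\emph{The far field.} Let $U(x,y)=\pa_y\Phi-V$. The region $D[g]$ has thickness $O(|s|^b)$ for $|s|\ge cr$. By Lemma \ref{green}, for $|\gamma|\ge1$,
\[
|\pa^\gamma U|\le C\int_{cr}^\infty s^{b-2-|\gamma|}ds+Cr^{\beta-|\gamma|}\le Cr^{\beta-|\gamma|}.
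\]
Since $V=-U(0,0)$, integration gives $\pa_y\Phi=O(r^\beta)$. Also $\Phi=0$ at $y=0$. Thus $\Phi$ contributes an element of $\cO^{b+\beta}$ to $\Psi(h)$, and multiplication by a real element of $\cO^\beta$ to $\Psi'(h)$.

\emph{The near field.} Here $\chi_\alpha=\chi(s/r)$ on $D[h]$. Parametrize $D[h]$ by $s$ and by $\ell\in(0,1)$, where $y'=((1-\ell)h_1+\ell h_2)(x+s)$. At fixed $(s,\ell)$ we have $|(r\pa_x)^j(z_i-z')|\le C_j|z_i-z'|$. For this reason all the bounds that follow persist under powers of $r\pa_x$.

Lemma \ref{green} gives
\[
G-G_0=O\Big(\frac r{|z-z'|}\Big),\qquad(\pa_y+\pa_{y'})(G-G_0)=O\Big(\frac1{|z-z'|}+\frac1w\Big).
\]
The integrals of these functions against $\chi$ over $D[h]$ are $O(wr^{1/2})$ and $O(r^{1/2})$. Next, $h_j(x+s)-h_j(x)=O(r^\beta|s|)$ and $|G_0|\le C\min(|s|^{-1},w^2|s|^{-3})$. Hence replacing $D[h]$ by the flat strip with heights $h_j(x)$, and then removing $\chi$, changes $\int\chi G_0$ by $O(r^\beta w)$. This proves the first assertion.

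\emph{The linearization.} The near part of $\Psi'(h)$ is \eqref{lin}. Let $G^0_{ij}(x,s)=G_0(z_i(x),(x+s,h_j(x)))$ be the kernel for the flat strip. By Lemma \ref{green} and the mean value theorem,
\[
G(z_i(x),z_j(x+s))=G^0_{ij}+\delta_{ij}\frac{a_i(x,s)}{|s|}+E_{ij},\qquad |a_i|\le Cr^{2\beta},\qquad |E_{ij}|\le\frac{Cr^\beta w}{(|s|+w)^2}+\frac{Cr}{|s|+w}.
\]
The bound for $a_i$ persists under $r\pa_s$, and the bound for $E_{ij}$ under $s\pa_s$ and $w\pa_s$. We now collect the errors in the symbol.
\begin{itemize}
\item The terms $a_i$ contribute $O(r^{2\beta}\log(e+r|k|))=O(r^\beta\lambda)$.
\item The terms $\chi E_{ij}$ have $L^1$ norm $O(r^\beta)$ in $s$, so they contribute $O(r^\beta)$.
\item For $G_0$, the last integral in \eqref{lin} equals $\sum_jJ_j\int\chi\,|z_i(x)-\bar z_j(x+s)|^{-1}ds$. Freezing the heights changes it by $O(r^\beta)$.
\item After freezing, all kernels are $O(w^2|s|^{-3})$ for $|s|\ge cr$; in the previous item this uses $J_1+J_2=0$. Removing $\chi$ therefore costs $O(r^{2\beta})$.
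\end{itemize}
The derivatives of $Q^0$ of positive order in $(\log h_1,\log d,\log|k|)$ are bounded. Thus the left symbol $q\Sigma$ of $\Psi'(h)$ satisfies
\begin{equation}\label{q}
\big|(r\pa_x)^i(k\pa_k)^j\big(q-Q^0(H,k)\big)\big|\le C_{ij}r^\sigma\lambda .
\end{equation}
The kernel is supported in $|s|\le2cr$, so $q\in S^{1/8,0}$. Integration by parts with $w\pa_s$ gives (iii). Since $\int|s||G^0_{ij}|\,ds\le Cw=Cr^{1+\beta}$, the frozen symbol, with $\chi$ retained, differs from its value at $k=0$ by an element of $S^{1,\beta}$. That value is $M(h)$ modulo $\cO^{2\beta}$, and $M(h)-M(H)\in\cO^\sigma$. This proves the second assertion, and (iv).

Finally, $G$ is symmetric, and the antisymmetric part of $\chi((x'-x)/r(x))$ is supported where $|s|\asymp r$. By \eqref{lin}, $\Psi'(h)\Sigma$ is therefore symmetric modulo $S^{-\infty,0}$. Its Weyl symbol is $q+\frac i2\pa_x\pa_kq$ modulo $S^{-3/2,0}$. We take for $Q$ the Hermitian part of $q$. Then $|e_0|\le C(|\pa_xq|+|k\pa_k\pa_xq|)$ with an absolute constant, and (i) and (ii) follow from \eqref{q}.
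\end{proof}

Fix $n=m+40$. The parameters $N$, $T_0$, $\varepsilon$ and $T$ are chosen below, in this order.

\medskip\noindent
{\bf Step 1.} (Approximate solution) For any given $N$ we construct $\bar h$, depending on $(g,X)$, such that $\bar h-H\in\cO^{b+\sigma}$, $\cE(\bar h)\in\cO^N$ and
\begin{equation}\label{half}
\sum_{j\le2}|(r\pa_\alpha)^j(\bar h-H)|\le\frac{\eta_0}2w,\qquad\|\pa_t(\bar h-H)\|_{L^2}\le\frac12 .
\end{equation}
The bounds do not depend on the time interval $(-T_0,0)$.

Let $\nu_l=b-1+2\sigma+l\sigma/2$ and $h^0=H$. By Lemmas \ref{profile} and \ref{key}, $\cE(h^0)\in\cO^{\nu_0}$. Suppose that $\cE(h^l)\in\cO^{\nu_l}$. Cut this residual off to $|x|\le1$, extend it by zero to $t<-T_0$, and apply $-\mathcal R_\mu$ with $\mu=\nu_l+1-\sigma/2>b+\sigma$. Multiply the result by $\chi(r/r_l)$, and call the product $f^l\in\cO^\mu$. For $r_l$ small, $f^l$ satisfies the bounds imposed on $\bar h-H$ in \eqref{half}, with an extra factor $2^{-l-1}$. Then $h^{l+1}=h^l+f^l$ obeys
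\[
\cE(h^{l+1})=\cE(h^l)+L_0f^l-\pa_x\int_0^1\big(\Psi'(h^l+af^l)-M(H)\big)f^l\,da .
\]
The first two terms cancel near $r=0$. The last belongs to $\cO^{\mu+\sigma-1}=\cO^{\nu_{l+1}}$ by Lemma \ref{key}. After finitely many steps we obtain $\bar h$.

\medskip\noindent
{\bf Step 2.} (Paralinearization) Let $\mathcal B$ be the set of real functions $f$ on $(-T_0,0)\times\Gamma$ with
\[
\|f\|_{n,N+1}+\|\pa_tf\|_{n-2,N}\le\varepsilon .
\]
We claim that, for $N$ large depending on $n$, for $\varepsilon$ small depending on $T_0$, and for $f\in\mathcal B$,
\begin{equation}\label{para}
\pa_\alpha\big(\Psi(\bar h+f)-\Psi(\bar h)\big)=P_ff+\mathcal S_f,\qquad\|\mathcal S_f\|_{n+1,N}\le C(T_0)\varepsilon^2,
\end{equation}
where $P_f$ is admissible with bounds independent of $T_0$ and $f$.

Take a partition of unity in $(t,\alpha)$ subordinate to boxes of size comparable to $r$, and divide $\alpha$, $s$ and $f$ by the size of the box. Norms now refer to a fixed enlargement of the rescaled interval, on both arcs when we are in the neck. Sobolev embedding in time gives
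\begin{equation}\label{sup}
\|f(t)\|_{H^{n-2}}\le\delta:=C(T_0)\,\varepsilon\,r^{N-1}.
\end{equation}

We use three standard facts about paraproducts $T_a$ \cite{Bony,Met,Tay}.
\begin{itemize}
\item If $\mathcal G(\alpha,U)$ is smooth and vanishes to second order at $U=0$, and $\|U\|_{H^{n-3}}\le1$, then
\[
\|\mathcal G(\alpha,U)-T_{\pa_U\mathcal G(\alpha,U)}U\|_{H^{n+2}}\le C\|U\|_{H^{n-3}}\|U\|_{H^{n-1}},
\]
where $C$ is controlled by finitely many derivatives of $\mathcal G$.
\item If $|\pa_\eta^ja(\alpha,\eta)|\le C\br\eta^{-2-j}$ for $j\le3$, then $T_a$ maps $H^n$ to $H^{n+2}$.
\item If $a(\alpha)\in C^\rho$, and $a^\sharp(\alpha,\eta)$ is its mollification at the scale $\br\eta^{-1/8}$, then $a^\sharp\in S^0_{1,1/8}$ and $T_a-a^\sharp(\alpha,D)$ has order $-\rho/8$.
\end{itemize}

Consider $\Psi(\bar h+f)-\Psi(\bar h)-\Psi'(\bar h)f$. The integral in \eqref{struct} contributes $\int\sgn(s)\mathcal G(\alpha,s,U_sf)\,ds$, with $\mathcal G$ vanishing to second order. We apply the first fact for each $s$ and integrate. The resulting symbol has the form \eqref{expand}, because $\pa_U\mathcal G(\alpha,s,U_sf)$ is $O(\delta)$ in $C^{n-5}$ as a function of $(\alpha,s)$.

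The term $\Phi^*$ contributes $\mathcal G^*(\alpha,f(\alpha))$, where
\[
\mathcal G^*(\alpha,a)=\Phi^*(\alpha,\bar h+a;\bar h+f)-\Phi^*(\alpha,\bar h;\bar h)-a\,\pa_a\Phi^*(\alpha,\bar h;\bar h)-D_h\Phi^*(\alpha,\bar h;\bar h)f
\]
is smooth in $(\alpha,a)$. In any fixed $C^j$ norm, and up to a power of $1/r$, we have $\mathcal G^*=O(1)$, $\mathcal G^*(\cdot,0)=O(\|f\|_{C^1}^2)$ and $\pa_a\mathcal G^*(\cdot,0)=O(\|f\|_{C^1})$. We subtract the two Taylor terms at $a=0$ and apply the first fact again. This contribution is then a paraproduct with a real coefficient, plus a remainder.

By the other two facts, the sum of both contributions is the operator with the left symbol
\[
c_1^\sharp\log\br\eta+c_2^\sharp+ic_3^\sharp\eta\br\eta^{-2},\qquad c_j\ \text{real},\qquad\|c_j\|_{C^{n-6}}\le Cr^{-C_n}\delta,
\]
applied to $f$, plus a remainder of size $Cr^{-C_n}\delta\|f\|_{H^n}$ in $H^{n+2}$. The exponent $C_n$ depends only on $n$. We now fix $N\ge\max(N_0,C_n+2)$, with $N_0$ from Theorem \ref{solv}. Then $Cr^{-C_n}\delta\le C(T_0)\varepsilon r\le r$ for small $\varepsilon$.

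Summing over the boxes and applying $\pa_\alpha$ gives \eqref{para}. The operator $P_f-\pa_\alpha\Psi'(\bar h)$ is diagonal, with symbol in $S^{9/8,0}$. It adds to $Q$ a real symbol, and its contributions to $Q$, $k\pa_kQ$, $r\pa_xQ$ and $re_0$ are $O(r\log(e+r|k|))=O(r^\sigma\lambda)$. Hence $P_f$ is admissible, with the constant $C_*$ of Lemma \ref{key}.

\medskip\noindent
{\bf Step 3.} (Fixed point) Choose $T_0\le1/V_*$ according to Theorem \ref{solv}. Let $\mathcal C$ be the set of functions $g$ with
\[
\sum_{j\le2}|(r\pa_\alpha)^j(g-H)|\le\eta_0w,\qquad\|\pa_t(g-H)\|_{L^2}\le1 .
\]
These functions are bounded in $L^\infty_tC^{1,\beta}_\alpha$, so $\mathcal C$ is compact in $C([-T_0,0];C^1)$. The set $\mathcal X=\{X:X(0)=0,\ |\dot X|\le V_*\}$ is compact in $C([-T_0,0])$, and $\mathcal B$ is compact in $L^2$. All three sets are convex.

To $(g,X,f)\in\mathcal C\times\mathcal X\times\mathcal B$ we associate the set of triples $(\bar h+f,\int_0^tV,\tilde f)$ with $\tilde f\in\mathcal B$ and
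\begin{equation}\label{fix}
\pa_t\tilde f-P_f\tilde f=\mathcal S_f-1_{\{t>-T\}}\,\cE(\bar h).
\end{equation}
By \eqref{half} and \eqref{sup}, $\bar h+f\in\mathcal C$ for small $\varepsilon$. The right side of \eqref{fix} has norm at most $C(T_0)\varepsilon^2+CT^{1/2}$ in $\cH^{n+1,N}$. Choosing $\varepsilon$ and then $T$ small, we see from Theorem \ref{solv} that the associated set is not empty. It is convex, because \eqref{fix} is linear in $\tilde f$.

The graph of this set-valued map is closed. Indeed, let $(g,X,f)$ converge. Then $V$ converges boundedly. The corrections of Step 1 converge locally uniformly in $t<0$, with all $\alpha$-derivatives, because each $\mathcal R_\mu$ is a fixed bounded operator. By interpolation, $f$ converges in $C^{n-4}_\alpha$, locally uniformly in $t<0$. So the coefficients of $P_f$ converge, and $\mathcal S_f$ converges in distributions by \eqref{para}. We may therefore pass to the limit in \eqref{fix}.

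The Kakutani--Fan theorem \cite{Fan} states that a map with closed graph and nonempty convex values, from a compact convex subset of a locally convex space to itself, has a fixed point. At a fixed point, $h=\bar h+f$ equals $g$ and $\dot X=V$. By \eqref{para} and \eqref{fix}, $\cE(h)=0$ for $t>-T$. Thus \eqref{goal} holds on $[-T,0)$.

\medskip\noindent
{\bf Step 4.} (The singularity) We have $h\in C([-T,0);H^{n-2})$. By \eqref{struct} and the equation, $h\in C^1([-T,0);H^{n-4})$, and $X\in C^1([-T,0))$. So we have constructed a $C^m$ patch solution. Step 1 and \eqref{sup} give \eqref{asym}. Since $h\in\mathcal C$, the curves converge in $C^1$ as $t\to0$, and $h_1(0,0)=h_2(0,0)=0$.

Outside $|x|\le1$ the curve stays away from $\pa\Omega$ and its curvature is bounded. For $|x|\le1$ we have $h_1\asymp r^b$ and
\[
\pa_x^2h_i=\tau^{b-2}W_i''(x/\tau)+O(r^{b-2+\sigma})=O(r^{b-2}).
\]
Here $W_i''\not\equiv0$, because $W_i\asymp\br\xi^b$. Since $b<3/2$, the three rates in \eqref{rates} follow. Returning to the original time variable completes the proof. \qed

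\section*{Appendix A: Proof of Theorem \ref{solv}}
\setcounter{equation}{0}\renewcommand{\theequation}{A.\arabic{equation}}
Let $L^*=-\pa_t-P^*$. By the Hahn--Banach theorem it suffices to prove
\begin{equation}\label{dual}
\|v\|_{-n-1,-N}\le C\|L^*v\|_{-n,-N-1},\qquad v\in C_0^\infty((-T_0,0)\times\Gamma).
\end{equation}
The bound for $\pa_tf$ then follows from the equation. For a Hermitian symbol $a$ and $\mathcal A=\Op a$,
\begin{equation}\label{comm}
-2\operatorname{Re}\br{L^*v,\mathcal Av}=\br{(-\pa_t\mathcal A+P\mathcal A+\mathcal AP^*)v,v}.
\end{equation}

\emph{The multiplier.} For $|x|\le1/2$ let $\varphi=x^{2N+1}+x(\tau/N^2)^{2N}$, and cut $\varphi$ off to $|x|\le1$. For $|x|\le1/2$ and $N\ge2$,
\begin{equation}\label{phi}
\varphi_x\ge c_Nr^{2N},\qquad|\varphi_t|+|\varphi|/r\le3\varphi_x/N .
\end{equation}
Let $\zeta\ge0$ be a smooth function on $\Gamma$ that vanishes for $|x|\le x_0/2$ and equals $1$ outside $|x|<x_0$. Let $\vartheta_1$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
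\[
\lambda_0=\log(e+k^2),\qquad\ell=\tau^\sigma\lambda_0,\qquad E(\ell)=\vartheta_1(2\ell)e^{C_2\ell},\qquad\mu=\br{rk}^{-2n-2}.
\]
With $d=H_2-H_1$, and with $C_0$ and $\vartheta$ from Lemma \ref{pos}, we take $a=a_1+a_2+a_3$, where
\begin{gather*}
a_1=\Big(\varphi\Sigma+\frac{iC_0}k\,\varphi_x\,\vartheta(|k|d)\,\vartheta_1(r|k|)\,\Sigma\Xi\Big)\mu,\\
a_2=C_1\zeta\tau\lambda_0\mu,\qquad a_3=E(\ell)\br k^{-2n-2}.
\end{gather*}
The term $a_1$ controls the neck and $a_2$ controls the rest of the curve. The term $a_3$ handles waves so short that they travel around the whole curve. The constants are chosen in the order $N$, $x_0$, $C_1$, $C_2$, $T_0$, with $T_0\le x_0\le1/2$.

On the support of $E$ we have $1/r\le C/\tau\le C\lambda_0^{1/\sigma}$, and $E\le C\br k^{1/32}$ if $T_0$ is small. Hence $a\in S^{1/8-2n-2,2N+1}$ and $\pa_ta\in S^{1/8-2n-2,2N}$, uniformly as $T_0$ decreases. We compute the symbol of the operator in \eqref{comm} modulo $S^{-1/4-2n-2,2N}$. This allows us to drop $e_1$, the brackets that involve $e_0$, and all second order terms of the composition formula. By (iii) we may also drop $Q_{12}$ on the supports of $a_2$ and $a_3$.

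For a scalar symbol $a_0$, the multiplier $a_0\Sigma$ then contributes
\begin{equation}\label{br}
-\pa_ta_0\,\Sigma+\pa_k(kQ)\,\pa_xa_0-k\,\pa_xQ\,\pa_ka_0+O(|e_0||a_0|).
\end{equation}
The scalar multipliers $a_2$ and $a_3$ contribute the same expression multiplied by $\Sigma$. The second term of $a_1$ has order $-1$ relative to $\mu$, and it contributes
\[
-C_0\,\varphi_x\,\vartheta\,\vartheta_1\,(Q\Xi+\Xi Q)\,\mu .
\]
Let $\mathfrak b_j$ denote the contribution of $a_j$. We estimate these Hermitian symbols for $r|k|\ge2$.

\emph{The neck.} Let $|x|\le x_0$, so that $r\le2x_0$. For small $x_0$, the terms $Cr^\sigma\lambda$ in (i) and (ii) are an arbitrarily small multiple of $\lambda$. Lemma \ref{pos}, \eqref{phi} and \eqref{br} give
\[
\mathfrak b_1\ge\big(c'-C'/N\big)\varphi_x\lambda\mu,
\]
where $c',C'>0$ depend only on $n$, $H$ and $C_*$. We set $N_0=2+2C'/c'$. Then $\mathfrak b_1\ge c''r^{2N}\lambda\mu$ for $|x|\le x_0$, with $c''>0$.

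\emph{The rest of the curve.} On the support of $\zeta$ we have $r\asymp1$, $\lambda\asymp\lambda_0$ and
\[
\mathfrak b_1\ge-C\lambda_0\mu,\qquad\mathfrak b_2\ge C_1\big(\zeta\lambda_0-C\tau\lambda_0^2\big)\mu .
\]
For large $C_1$, and after decreasing $c''$, it follows that on all of $\Gamma$
\begin{equation}\label{b12}
\mathfrak b_1+\mathfrak b_2\ge\big(c''r^{2N}\lambda-C\tau^{1-\sigma}\ell\,\lambda_0\,1_{\operatorname{supp}\zeta}\big)\mu .
\end{equation}

\emph{The shortest waves.} Where $\ell\ge1/2$, condition (i) gives
\[
|\pa_xQ|+|e_0|\le C\big(\tau^{-1}+\tau^{\sigma-1}\lambda_0\big)\le C\tau^{\sigma-1}\lambda_0 .
\]
The symbol $a_3$ does not depend on $x$. Also $|k\pa_k\ell|\le2\tau^\sigma$ and $E'\ge C_2E$. For $C_2$ large and $T_0$ small,
\[
\mathfrak b_3\ge\tau^{\sigma-1}\lambda_0\big(\sigma E'-C\tau^\sigma E'-CE\big)\br k^{-2n-2}\ge\frac\sigma2\,\tau^{\sigma-1}\lambda_0E'\br k^{-2n-2}.
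\]
For small $T_0$ this dominates the negative term in \eqref{b12} where $\ell\ge1$. Where $\ell\le1$, that term is absorbed by half of the positive term in \eqref{b12}.

We have shown that $\mathfrak b=\sum\mathfrak b_j\in S^{3/8-2n-2,2N}$ satisfies
\[
\mathfrak b\ge\Big(\frac{c''}2-\frac C{\br{rk}}\Big)r^{2N}\mu
\]
for all $k$. The sharp G\aa rding inequality and \eqref{comm} give
\[
\|v\|_{-n-1,-N}^2\le C\|L^*v\|_{-n,-N-1}\|v\|_{-n-1,-N}+C\|v\|_{-n-9/8,-N}^2 .
\]
By interpolation,
\begin{equation}\label{high}
\|v\|_{-n-1,-N}\le C\|L^*v\|_{-n,-N-1}+C\|v\|_{-n-3,-N},
\end{equation}
and $C$ does not increase when $T_0$ decreases.

\emph{The lower order term.} Let $\omega=\chi(x/r_0)$ in the neck, with $T_0\le r_0\le1$. Lemma \ref{hyd} and duality give
\[
\|\omega v\|_{-n-3,-N}\le C\|L_0^*(\omega v)\|_{-n-3,-N-1}.
\]
We write
\[
L_0^*(\omega v)=\omega L^*v+\omega(P^*-P_0^*)v+[L_0^*,\omega]v .
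\]
By (iv), the middle term has norm at most $Cr_0^\sigma\|v\|_{-n-1,-N}$. The commutator term and $(1-\omega)v$ are bounded by $C(r_0)\|\tilde\omega v\|_{L^2_tH^{-n-3}}$, where $\tilde\omega(\alpha)$ vanishes near $x=0$. Since $v$ has compact support in time,
\[
\|\tilde\omega v\|_{L^2_tH^{-n-3}}\le T_0\|\tilde\omega\pa_tv\|_{L^2_tH^{-n-3}}\le C(r_0)T_0\big(\|L^*v\|_{-n,-N-1}+\|v\|_{-n-1,-N}\big).
\]
Altogether,
\[
\|v\|_{-n-3,-N}\le C(r_0)\|L^*v\|_{-n,-N-1}+\big(Cr_0^\sigma+C(r_0)T_0\big)\|v\|_{-n-1,-N}.
\]
We choose $r_0$ and then $T_0$ small and insert this in \eqref{high}. This proves \eqref{dual}. \qed

\section*{Appendix B: Proof of Lemma \ref{green}}
For the half-plane there is nothing to prove. Otherwise, let $\mathbf G$ be the Dirichlet Green function of the Laplacian in $\Omega\times\Rr$. Let $\mathbf z=(\kappa(z),x_3)$, $\mathbf z'=(\kappa(z'),0)$ and $\mathbf z^*=(\kappa(\bar z'),0)$. Expanding in Dirichlet eigenfunctions of $\Omega$ shows that $\mathbf G(\mathbf z,\mathbf z')$ is the kernel of $\frac12\Lambda^{-1}e^{-|x_3|\Lambda}$. Hence $G=2\pi\mathbf G$ at $x_3=0$. The bound $0\le4\pi\mathbf G\le|\mathbf z-\mathbf z'|^{-1}$ and rescaled Schauder estimates give the first assertion.

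The function
\[
v=4\pi\mathbf G-|\mathbf z-\mathbf z'|^{-1}+|\mathbf z-\mathbf z^*|^{-1}
\]
is harmonic in $\mathbf z$ in the box $|x|<15$, $0<y<15$, $|x_3|<1$. Let $\mathbf R=|\mathbf z-\mathbf z^*|$ and $v_{lj}=(\pa_x+\pa_{x'})^l(y'\pa_{y'})^jv$. We show by induction on $l$ that $|\pa^\gamma_{\mathbf z}v_{lj}|\le C\mathbf R^{-|\gamma|}$.

Near the faces of the box other than $y=0$ this holds because $\mathbf G$ is smooth off the diagonal, up to the boundary in both variables. On $y=0$, both $|\mathbf z-\mathbf z'|^2$ and $|\mathbf z-\mathbf z^*|^2$ equal $(x-x')^2+y'^2+x_3^2$ plus a smooth function that vanishes to third order in $(x-x',y')$. So the boundary values of $v_{lj}$ and their tangential derivatives obey the stated bounds.

In the chart, the Laplacian is $\operatorname{div}(\mathbf a\nabla)$ with $\pa_x^i\mathbf a=O(y)$ for $i\ge1$. By the induction hypothesis,
\[
\operatorname{div}(\mathbf a\nabla v_{lj})=-\sum_{i=1}^l\binom li\operatorname{div}\big((\pa_x^i\mathbf a)\nabla v_{l-i,j}\big)=O(\mathbf R^{-1}),
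\]
and each further derivative costs a factor $\mathbf R^{-1}$. The Laplacian of $\mathbf R$ is $2/\mathbf R$, so the maximum principle with the barrier $C(C-\mathbf R)$ bounds $v_{lj}$. Rescaled Schauder estimates bound its derivatives, and this completes the induction.

Finally, $2G_1=v+R^{-1}-\mathbf R^{-1}$ at $x_3=0$. There $\mathbf R^2-R^2$ is smooth and vanishes to third order in $(x-x',y,y')$. Hence $R^{-1}-\mathbf R^{-1}$ satisfies the same bounds as $v$, and the lemma follows. \qed

\end{document}
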